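# On equilibria of the Kyle model with general value distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Kyle's model of insider trading for an arbitrary distribution of the asset value with finite variance. Pricing rules and strategies are not assumed to be linear, Markovian or continuous. The market makers face a Bayesian filtering problem whose forward map, the insider's optimal order, may be discontinuous and random. Using bounds on the posterior that do not depend on the regularity of this map, we prove that the model with $N$ trading periods has an equilibrium for every $N$, once a payoff-irrelevant public signal is available between periods. We then prove that Back's equilibrium is the only equilibrium outcome in continuous time, among all path-dependent pricing rules. For bounded values, the prices of every $N$-period equilibrium converge to it at an explicit rate.

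## 1. Introduction

Kyle's model [11] is the standard description of how private information enters prices. An asset has a terminal value $V$, which is known to a single *insider*. In period $n=1,\dots,N$ she orders $X_n$ units, and *noise traders* order an independent Gaussian amount $Z_n$. Competitive *market makers* see only the total order, and set

$$
Y_n=X_n+Z_n,\qquad P_n=\mathbb E[V\mid Y_1,\dots,Y_n].\tag{1.1}
$$

In an *equilibrium*, the insider maximizes the expectation of $\sum_nX_n(V-P_n)$ against the pricing rule, and the pricing rule satisfies (1.1) for her strategy.

For Gaussian $V$, Kyle found a linear equilibrium and identified its limit as $N\to\infty$. Back [1] extended the continuous-time equilibrium to non-Gaussian values. Both constructions start from an ansatz, and they leave three basic questions.

The first is *existence in discrete time* when $V$ is not Gaussian. Linear equilibria exist only for special distributions [3]. Kühn and Lorenz [10] proved existence for several periods when values, noise and orders range over finite sets. They treated a continuum of orders in the single-period game, and showed that mixed strategies cannot be avoided in general. We know of no general existence theorem for several periods with Gaussian noise and unrestricted orders.

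The second is *uniqueness in continuous time*. The known results concern pricing rules that are functions of time and of a possibly weighted cumulative order flow [1, 4, 6]. Qiao and Zhang [16] dispense with this structure, but only for a short horizon and in a class of equilibria that excludes Back's.

The third is *convergence*: do the discrete equilibria approach the continuous one? Beyond Kyle's linear solution, the closest results known to us concern other games, namely zero-sum repeated games [7] and Glosten–Milgrom models [5].

Our starting point is the work of Lanthaler, Mishra and Weber [12] on data assimilation for ill-posed PDEs. They observed that measurement noise makes a posterior a bounded reweighting of the prior, depending continuously on the measurement, however unstable the forward map is. Families of approximate posteriors can therefore be compact even if the forward maps do not converge. In (1.1) the forward map is the insider's strategy. It maximizes a non-concave functional, so no regularity can be expected of it. We use this principle, and estimates that hold for arbitrary strategies, to prove the following.

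- The $N$-period model has an equilibrium, for every $N$ and every value distribution with finite variance, if a public randomization device is available between periods.
- In continuous time, every equilibrium has the pricing rule and the outcome found by Back. In particular, Kyle's continuous-time Gaussian model has no nonlinear equilibrium pricing rule.
- For bounded values, all $N$-period equilibria converge to Back's, at a rate independent of the equilibrium. For unbounded values this holds under a growth condition on prices.

We do not prove that the public signal can be removed when $N\ge2$, and we do not address uniqueness for fixed $N$ (see [14] for $N=1$).

Several other ideas are borrowed. Public randomization as a way to restore closedness of the equilibrium set comes from Harris, Reny and Robson [9]. Encoding a strategy by conditional laws given public information is the common-information method [15]. The link between the insider's profit and optimal transport appears in [2, 7], and the Brownian bridge strategy is Back's.

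### 1.1. Organization

Section 2 defines the two models. Section 3 relates them to Bayesian inverse problems and states the main results, which are proved in Section 4. Section 5 discusses their scope. The appendix collects facts about the quantile coupling.

## 2. Mathematical setting and notation

Throughout, $V$ has a law $\mu$ on $\mathbb R$ with finite, non-zero variance. We write $v_*<v^*$ for the infimum and supremum of its support, and $\operatorname{sd}$ for standard deviation. The horizon and the total noise variance are normalized to one.

### 2.1. Trading in discrete time

Put $\Delta=1/N$ and let $\varphi$ be the density of $\mathcal N(0,\Delta)$. The noise orders $Z_n$ have density $\varphi$. The *public signals* $\xi_1,\dots,\xi_N$ and the insider's *private randomizer* $U$ are uniform on $[0,1]$. All these variables and $V$ are independent. The public history before the $n$-th trade is

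$$
h_n=(\xi_1,Y_1,\dots,\xi_{n-1},Y_{n-1},\xi_n).
$$

A *strategy* specifies each $X_n$ as a Borel function of $(V,U,h_n)$, and $Y_n=X_n+Z_n$. A *pricing rule* specifies $P_n=p_n(h_n,Y_n)$. It is *rational* for the strategy if $P_n=\mathbb E[V\mid h_n,Y_n]$. Under every strategy, the law of $h_n$ is equivalent to Lebesgue measure. Hence rational prices are determined almost everywhere, and there are no off-path beliefs to choose.

The expected execution price and the expected gain in period $n$ are

$$
\bar p_n(h,x)=\int p_n(h,y)\varphi(y-x)\,dy,\qquad g_n=X_n\big(V-\bar p_n(h_n,X_n)\big).
$$

For rational prices, $\bar p_n$ is finite by Proposition 3.1 below. A strategy is *admissible* if all negative parts $g_n^-$ are integrable. Its *profit* is then $\Pi=\sum_n\mathbb Eg_n\in(-\infty,\infty]$. This equals $\mathbb E\sum_nX_n(V-P_n)$ whenever the summands are integrable.

**Definition 2.1 (Discrete equilibrium).** An *equilibrium* is a strategy together with a rational pricing rule, such that the strategy is admissible and no admissible strategy has a larger profit against that rule.

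### 2.2. Trading in continuous time

A *strategy* is a progressively measurable process $\theta$ on a filtered space on which $V$ is $\mathcal F_0$-measurable and $Z$ is a Brownian motion. We require $\int_0^t\theta_s^2\,ds<\infty$ a.s. for $t<1$. Randomization is allowed. The order flow is

$$
Y_t=Z_t+\int_0^t\theta_s\,ds .
$$

A *pricing rule* is any progressively measurable functional $p(t,y)$ on $C[0,1)$ such that $\int_0^tp(s,y)^2ds<\infty$ for all $y$ and $t<1$. It is *rational* if $P_t=p(t,Y)$ equals $\mathbb E[V\mid\mathcal F^Y_t]$ for a.e. $t$. A strategy is *admissible* if $\mathbb E\int_0^1((V-P_t)\theta_t)^-dt<\infty$, and its profit is $\Pi=\mathbb E\int_0^1(V-P_t)\theta_t\,dt$. Equilibrium is defined as in Definition 2.1.

### 2.3. Back's pricing rule

Let $G$ be standard normal, and let $T$ be the nondecreasing function for which $T(G)$ has law $\mu$. Set

$$
\rho=\mathbb E[GT(G)]>0,\qquad H(t,y)=\mathbb E\,T\big(y+\sqrt{1-t}\,G\big).
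$$

For $t<1$ the function $H$ is smooth and strictly increasing in $y$. *Back's pricing rule* is $p(t,y)=H(t,y_t)$. We also use

$$
\omega(r)=\mathbb E[T(G+r)-T(G-r)],
$$

which tends to $0$ as $r\downarrow0$.

## 3. Main results

### 3.1. Connection with Bayesian inverse problems

Let $\mathcal P$ be the set of probability measures $\gamma(dv,dx)$ on $\mathbb R^2$ with $\int v^2d\gamma<\infty$. Convergence in $\mathcal P$ means weak convergence together with convergence of this moment, which makes $\mathcal P$ a Polish space. Laws of $V$ alone carry the analogous topology.

Let $(V,X)\sim\gamma$ and $Y=X+Z$, with $Z$ independent of density $\varphi$. The density of $Y$ and the posterior of $V$ are

$$
f_\gamma(y)=\int\varphi(y-x)\,d\gamma,\qquad
\nu_{\gamma,y}(A)=\frac1{f_\gamma(y)}\int 1_A(v)\varphi(y-x)\,d\gamma .
$$

Let $p_\gamma(y)$ be the mean of $\nu_{\gamma,y}$. Put $\bar p_\gamma=p_\gamma*\varphi$ and $\lambda(\gamma)=\mathbb E[Zp_\gamma(Y)]$. The next proposition is the form in which we use the principle of [12].

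**Proposition 3.1 (Stability of the posterior).** The measure $\nu_{\gamma,y}$ is equivalent to the first marginal of $\gamma$. If $\gamma(|x|\le R)\ge\frac12$, its density is at most $2e^{(|y|+R)^2/2\Delta}$, and

$$
|p_\gamma(y)|\le\Big(2\int v^2d\gamma\Big)^{1/2}e^{(|y|+R)^2/4\Delta}.\tag{3.1}
$$

The quantities $f_\gamma(y)$, $\nu_{\gamma,y}$, $p_\gamma(y)$, $\bar p_\gamma(x)$ and $\lambda(\gamma)$ are jointly continuous in their arguments.

*Proof.* We have $0<\varphi\le\varphi(0)$ and $f_\gamma(y)\ge\frac12\varphi(|y|+R)$. This gives the claims on the density, and (3.1) follows by Cauchy–Schwarz. Since $\varphi$ is bounded and uniformly continuous, $f_\gamma(y)$, $\nu_{\gamma,y}$ and $p_\gamma(y)$ are continuous.

Along a convergent sequence in $\mathcal P$, the bound (3.1) holds with uniform constants and is integrable against $\varphi(y-x)$. Dominated convergence gives the continuity of $\bar p$. Along the same sequence, $Zp_\gamma(Y)$ converges in law and is bounded in $L^{3/2}$, because $\|p_\gamma(Y)\|_2\le\|V\|_2$. Hence $\lambda$ is continuous. ∎

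Given a strategy, let $\gamma_n$ be the conditional law of $(V,X_n)$ given $h_n$. Its rational prices are $P_n=p_{\gamma_n}(Y_n)$, and we always use this version. The *public process* $\Theta_n=(\gamma_1,Y_1,\dots,Y_{n-1},\gamma_n)$ has two properties:

- **(P.1)** The first marginal of $\gamma_1$ is $\mu$, and that of $\gamma_{n+1}$ is $\nu_{\gamma_n,Y_n}$.
- **(P.2)** Given $\Theta_n$, the variable $Y_n$ has density $f_{\gamma_n}$.

Conversely, every process law satisfying (P.1)–(P.2) comes from a strategy. Use $\xi_n$ to draw $\gamma_n$ from its conditional law given $(\Theta_{n-1},Y_{n-1})$, and use fresh private randomness to draw $X_n$ from $\gamma_n(dx\mid V)$. By induction, $\gamma_n$ is then the conditional law of $(V,X_n)$ given $h_n$.

By Proposition 3.1, both properties pass to limits in law. Strategies may oscillate as functions of past order flows, and in the limit the public signal records these oscillations.

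### 3.2. Existence, uniqueness and convergence

**Theorem 3.2 (Existence in discrete time).** For every $N\ge1$, the $N$-period model has an equilibrium. It can be chosen not to use $\xi_1$, so no public signal is needed when $N=1$.

The proof is given in Sections 4.1–4.5.

**Theorem 3.3 (Uniqueness in continuous time).** The continuous-time model has an equilibrium. In every equilibrium:

1. the profit is $\rho$;
2. $p(t,y)=H(t,y_t)$ for a.e. $t$ and Wiener-a.e. $y$;
3. $Y$ is a Brownian motion in its own filtration, and $V=T(Y_1)$.

In particular, the joint law of $(V,Y,P)$ is unique.

The existence statement is Back's. The theorem is proved in Section 4.6.

**Example 3.4 (Gaussian values).** If $\mu=\mathcal N(m,s^2)$, every equilibrium price is $P_t=m+sY_t$. If the strategy is adapted to the filtration of $(V,Y)$, it is the drift of $Y$ in that filtration. It therefore equals Kyle's strategy $\theta_t=(V-P_t)/(s(1-t))$.

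For the last result, let $\mathbb Q_N$ be the law under which the $\xi_n$ and $Y_n$ are independent, with $\xi_n$ uniform and

$$
Y_n\sim\mathcal N\Big(0,\ \Delta\,\frac{N+2-n}{N+1-n}\Big).
$$

For a pricing rule, put

$$
M_N=\inf_{c\in\mathbb R}\max_n\|p_n-c\|_{L^2(\mathbb Q_N)},\qquad
\varepsilon_N=\frac\rho{N+1}+\sqrt2\,M_N\frac{\log(N+1)}{\sqrt N}.
$$

**Theorem 3.5 (Convergence).** Every $N$-period equilibrium satisfies $\rho-\varepsilon_N\le\Pi\le\rho$. On an extension of the probability space there is a Brownian motion $B$ such that, for all $r,\eta>0$,

$$
\mathbb P\Big(\max_n\big|P_n-H(n/N,B_{n/N})\big|\ge\eta\Big)\le\frac{\varepsilon_N/r+\omega(r)}{\eta}.\tag{3.2}
$$

If $D=v^*-v_*<\infty$, then $\varepsilon_N\le2DN^{-1/2}\log(N+1)$. For a suitable $r$, the right side of (3.2) is then at most $3D\eta^{-1}N^{-1/4}\sqrt{\log(N+1)}$.

The proof is given in Section 4.7.

**Remark 3.6 (Unbounded values).** For general $\mu$, prices converge in law to Back's along every sequence of equilibria with $M_N=o(\sqrt N/\log N)$. This condition holds, for example, if $|p_n|$ is bounded by a fixed polynomial in $\max_{m\le n}|Y_1+\dots+Y_m|$.

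## 4. Derivation of the main results

### 4.1. The profit identity

We first show that the insider's expected gain is the noise traders' expected loss. Fix a period with rational prices and drop the index $n$.

**Lemma 4.1.** Let $\chi:\mathbb R\to[0,1]$ be $1$-Lipschitz and constant on each of $(-\infty,-2]$, $[-1,1]$ and $[2,\infty)$. Put $\chi_L=\chi(\cdot/L)$ for $L\ge1$. If $X$ is bounded or $\chi$ has compact support, then

$$
\big|\mathbb E[g\chi_L(X)]+\mathbb E[Z(V-P)\chi_L(Y)]\big|
\le\mathbb E\Big[|V-P|\,(2|Z|+Z^2)\,1_{\{L-|Z|\le|X|\le2L+|Z|\}}\Big].\tag{4.1}
$$

If $g^+$ or $g^-$ is integrable, then $g$ is integrable and

$$
\mathbb Eg_n=\mathbb E[Z_nP_n]=\mathbb E\lambda(\gamma_n).\tag{4.2}
$$

*Proof.* We have $\mathbb E[g\chi_L(X)]=\mathbb E[X(V-P)\chi_L(X)]$. Rationality gives $\mathbb E[Y(V-P)\chi_L(Y)]=0$, that is,

$$
\mathbb E[X(V-P)\chi_L(Y)]=-\mathbb E[Z(V-P)\chi_L(Y)].
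$$

The difference $\chi_L(X)-\chi_L(Y)$ is at most $|Z|/L$ in modulus, and vanishes outside the event in (4.1). This proves (4.1).

Now take $\chi(x)=\min(1,(2-|x|)^+)$ and let $L\to\infty$. The right side of (4.1) tends to zero by dominated convergence, so $\mathbb E[g\chi_L(X)]\to\mathbb E[ZP]$. Monotone convergence, applied to $g^+$ and $g^-$, completes the proof. ∎

### 4.2. Dynamic programming

Fix a strategy, its rational prices, and a bound $K\in\mathbb N\cup\{\infty\}$ on order sizes. Define $J_{N+1}=0$ and

$$
J_n(v,h)=\sup_{|x|\le K}\Big\{x\big(v-\bar p_n(h,x)\big)+\iint\varphi(y-x)J_{n+1}(v,h,y,\xi)\,d\xi\,dy\Big\}.\tag{4.3}
$$

By backward induction, $J_n$ takes values in $[0,\infty]$ and is convex in $v$. The expression in braces is lower semicontinuous in $x$, by Fatou's lemma. So the supremum may be restricted to rational $x$, and $J_n$ is Borel.

Against these prices, every strategy bounded by $K$ satisfies

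$$
J_n(V,h_n)\ge g_n+\mathbb E\big[J_{n+1}(V,h_{n+1})\mid V,U,h_n\big].\tag{4.4}
$$

Write $\mathbb EJ_1$ for $\mathbb EJ_1(V,h_1)$. If it is finite, every admissible strategy bounded by $K$ has profit at most $\mathbb EJ_1$, and equality forces equality in (4.4).

We call the given strategy a *$K$-equilibrium* if it is admissible, is bounded by $K$, and has profit $\mathbb EJ_1<\infty$. An $\infty$-equilibrium is an equilibrium.

### 4.3. Approximate equilibria

**Lemma 4.2.** For $K<\infty$ and $\varepsilon>0$, there is a strategy bounded by $K$ and not using public signals such that, with its rational prices, $\mathbb EJ_1\le\Pi+\varepsilon$.

*Proof.* Partition $\mathbb R$ into finitely many *cells*: intervals of length $\delta$ covering $[-R,R)$, and two half-lines. A *plan* assigns an order in $[-K,K]$ to each period and each sequence of cells of past order flows. The plans form a finite-dimensional cube $\mathcal C$. The set $\Sigma$ of probability measures on $\mathbb R\times\mathcal C$ with first marginal $\mu$ is convex and weakly compact. Each $\sigma\in\Sigma$ defines a strategy.

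Let $q^\sigma_n$ be the conditional mean of $V$ given the cells of $Y_1,\dots,Y_n$. Every cell sequence has a probability that is positive and continuous in the plan, so $q^\sigma$ is continuous in $\sigma$. The profit of $\sigma'$ against $q^\sigma$ is jointly continuous, and is affine in $\sigma'$. The Fan–Glicksberg theorem [8] gives a $\sigma$ that is optimal in $\Sigma$ against $q=q^\sigma$. Against $q$, expected gains and cell transition probabilities depend only on the value, the past cells and the current order. By backward induction, $\sigma$ is optimal against $q$ among all strategies bounded by $K$.

Let $p$ be the exact rational price for $\sigma$. As a function of the plan, the likelihood of $(y_1,\dots,y_n)$ is proportional to

$$
\prod_{m\le n}\exp\big(x_my_m/\Delta-x_m^2/2\Delta\big),
$$

where the orders $x_m$ depend on $y$ only through its cells. For two points in the same sequence of bounded cells, the posteriors therefore have a density ratio in $[e^{-a},e^{a}]$, where $a=2NK\delta/\Delta$. On these cells,

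$$
|p_n-q_n|\le(e^a-1)\,\mathbb E\big[|V|\,\big|\,Y_1,\dots,Y_n\big].
$$

The remaining event is contained in $\{\max_m|Z_m|\ge R-K\}$. Hence, under $\sigma$,

$$
\|p_n-q_n\|_2\le(e^a-1)\|V\|_2+2\big\|V1_{\{\max_m|Z_m|\ge R-K\}}\big\|_2.\tag{4.5}
$$

Under any strategy bounded by $K$, the density of $(Y_1,\dots,Y_N)$ lies between $\prod\varphi(|y_n|+K)$ and $\prod\varphi((|y_n|-K)^+)$. Its likelihood ratio with respect to the law under $\sigma$ is thus bounded in $L^2$ by a constant $C(K,N)$. By Cauchy–Schwarz and (4.5), replacing $q$ by $p$ changes every such profit by at most $\varepsilon/2$, if $\delta$ is small and $R$ is large.

Finally, the likelihood formula shows that $p_n$ grows at most exponentially in $y$. The functions $J_n$ are therefore finite. Choosing near-maximizers among the rationals in (4.3) shows that $\mathbb EJ_1$ is the supremum of the profits of strategies bounded by $K$. ∎

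### 4.4. Passage to the limit

**Proposition 4.3.** Let the integers $K_k$ either all equal $K$ or tend to $K=\infty$. For each $k$, take a strategy bounded by $K_k$, with rational prices, profit $\Pi^k$ and value functions $J_n^k$. Suppose that $\mathbb EJ^k_1\le\Pi^k+o(1)$ and that the public processes converge in law. Then the limit is the public process of a $K$-equilibrium.

*Proof.* Realize the limit by a strategy as in Section 3.1. This strategy is bounded by $K$. Let $J_n$ be its value functions. They depend on $h_n$ only through $\Theta_n$, by backward induction.

The function $\lambda$ is continuous, and $\mathbb E\lambda(\gamma^k_n)^2\le\Delta\,\mathbb EV^2$. So (4.2) gives

$$
\Pi^k\to\Pi^\infty:=\sum_n\mathbb E\lambda(\gamma_n).
$$

Fix $v$. We claim that

$$
\mathbb EJ_1(v,h_1)\le\liminf_k\mathbb EJ_1^k(v,h_1).\tag{4.6}
$$

Pass to a subsequence that attains the lower limit, and along which the public process and the variables $J^k_n(v,h_n)\in[0,\infty]$ converge jointly in law. Denote the limits of the latter by $j_n$. For rational $|x|\le K$ put

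$$
b_n=x\big(v-\bar p_{\gamma_n}(x)\big),\qquad \ell_n=\frac{\varphi(Y_n-x)}{f_{\gamma_n}(Y_n)}.
$$

By Proposition 3.1, these are continuous functions of the public process. For large $k$, (4.3) gives

$$
J_n^k\ge b^k_n+\mathbb E[\ell^k_nJ^k_{n+1}\mid h_n].
$$

Multiply this by $\psi(\Theta^k_n,J^k_n)$, where $\psi\ge0$ is bounded and continuous and vanishes when $J_n^k+|b_n^k|$ is large, and take expectations. The terms containing $J^k_n$ and $b^k_n$ converge. The remaining term is nonnegative and lower semicontinuous. Thus

$$
j_n\ge b_n+\mathbb E[\ell_nj_{n+1}\mid\Theta_n,j_n],
$$

the case $j_n=\infty$ being trivial. The variables $\hat\jmath_n=\mathbb E[j_n\mid\Theta_n]$ then satisfy

$$
\hat\jmath_n\ge b_n+\mathbb E[\ell_n\hat\jmath_{n+1}\mid\Theta_n]
$$

for all rational $|x|\le K$. Backward induction gives $\hat\jmath_n\ge J_n(v,h_n)$, and Fatou's lemma gives (4.6).

Integrating (4.6) against $\mu$, and using Fatou's lemma again, yields $\mathbb EJ_1\le\Pi^\infty<\infty$. For the limiting strategy, (4.4) gives $g_1^+\le J_1(V,h_1)$. By Lemma 4.1, $g_1$ is integrable with mean $\mathbb E\lambda(\gamma_1)$. Then (4.4) shows that $J_2(V,h_2)$ is integrable, and we repeat the argument. The strategy is therefore admissible, with profit $\Pi^\infty\ge\mathbb EJ_1$. The reverse inequality holds by Section 4.2. ∎

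### 4.5. Removing the bound on orders

Consider a $K$-equilibrium with $K<\infty$. For $m\ge n$, rationality gives

$$
\mathbb E[g_m\mid h_n]=\mathbb E[Z_m(P_m-P_{m-1})\mid h_n],\qquad P_0:=\mathbb EV.
$$

Since (4.4) is an equality, Cauchy–Schwarz and the orthogonality of martingale increments yield

$$
\mathbb E[J_n(V,h_n)\mid h_n]\le\operatorname{sd}(V\mid h_n).
$$

Fix a history $h=h_n$ outside a null set. Write $\gamma=\gamma_n$, with first marginal $\nu$. Put $J=J_n(\cdot,h)$ and $J_+(v,y)=\int J_{n+1}(v,h,y,\xi)\,d\xi$. Then $\gamma$ is supported on $|x|\le K$, the function $J$ is convex, $J,J_+\ge0$, and the following hold:

- **(E.1)** For all $v$ and $|x|\le K$,
$$x(v-\bar p_\gamma(x))+\int\varphi(y-x)J_+(v,y)\,dy\le J(v),$$
with equality $\gamma$-a.e.
- **(E.2)** $\int J\,d\nu\le\operatorname{sd}(\nu)$, and $\int J_+(v,y)\,\nu_{\gamma,y}(dv)\le\operatorname{sd}(\nu_{\gamma,y})$ for a.e. $y$.

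**Lemma 4.4.** Let $\mathcal K$ be a compact set of laws, each with the same support as $\mu$. The set of all $\gamma$ that have first marginal in $\mathcal K$, and satisfy the conditions above for some $K\in\mathbb N$, $J$ and $J_+$, is relatively compact in $\mathcal P$.

*Proof.* It suffices to show that the laws of $X$ are tight. Otherwise there is a sequence along which $\nu$ converges in $\mathcal K$, and the law of $X$ converges on $[-\infty,\infty]$ to a limit with mass at infinity. By symmetry, assume that it has mass $m>0$ at $+\infty$. We suppress the index of the sequence.

Let $(V,X)\sim\gamma$, $Y=X+Z$ and $P=p_\gamma(Y)$. The variables $V^2$ and $P^2$ are uniformly integrable. Choose $L\to\infty$ so slowly that

$$
\mathbb P(X>3L)\to m,\qquad\mathbb P(L/4\le|X|\le3L)\to0 .
$$

The events $\{X>L\}$, $\{X>2L\}$ and $A=\{Y>L/2\}$ then differ by events of vanishing probability.

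*Step 1: large orders come from the highest value.* Fix $v\in(v_*,v^*)$. By convexity, $J\ge J(v)$ on one of the half-lines $(-\infty,v)$ and $(v,\infty)$. Both have $\nu$-mass bounded away from zero, so $J(v)$ stays bounded by (E.2).

By (E.1), $\bar p_\gamma(x)\ge v-J(v)/x$ for $0<x\le K$. Hence $\liminf\mathbb E[P;X>L]\ge mv$. Since $\mathbb E[P;A]=\mathbb E[V;A]$, we obtain $\liminf\mathbb E[V;A]\ge mv$ for all $v<v^*$. It follows that $v^*<\infty$ and that

$$
\mathbb E[(V-P)^2;A]\le\mathbb E[(v^*-V)^2;A]\to0.\tag{4.7}
$$

*Step 2: large orders earn nothing.* Let $\chi(x)=\min(1,(x-1)^+)$. Equality in (E.1) gives

$$
\mathbb E[J(V)\chi_L(X)]=\mathbb E[g\chi_L(X)]+\mathbb E[J_+(V,Y)\chi_L(X)].
$$

The first term tends to zero, by (4.1), (4.7) and the choice of $L$. In the second term, the part where $Y>X/2$ is at most $\mathbb E[\operatorname{sd}(\nu_{\gamma,Y});A]$ by (E.2). This tends to zero by (4.7).

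For $y\le x/2$ we have $\varphi(y-x)\le e^{(1-x)/2\Delta}\varphi(y-x+1)$. Apply (E.1) to the order $x-1$, and use $\bar p_\gamma\le v^*$. The part where $Y\le X/2$ is then at most

$$
\mathbb E\Big[e^{(1-X)/2\Delta}\big(J(V)+X(v^*-V)\big);\,X>L\Big],
$$

which also tends to zero. Thus $\mathbb E[J(V)\chi_L(X)]\to0$.

*Step 3: a contradiction.* By (E.1), $J(V)\ge V-\bar p_\gamma(1)$. Multiply by $\chi_L(X)$ and take expectations. Steps 1 and 2 give $\bar p_\gamma(1)\to v^*$. Since $p_\gamma\le v^*$, this means that

$$
p_\gamma\to v^*\quad\text{in }L^1_{\rm loc}(\mathbb R).\tag{4.8}
$$

As $f_\gamma\le\varphi(0)$, we deduce that $\mathbb E[v^*-V;|Y|\le R]\to0$ for every $R$.

If the limiting law of $X$ had no mass at $-\infty$, this fact, (4.7) and uniform integrability would give $\mathbb E[v^*-V]\to0$. That is impossible, because the limit of $\nu$ has the same support as $\mu$. So there is mass at $-\infty$. The mirror image of the argument then gives $v_*>-\infty$ and $p_\gamma\to v_*$ in $L^1_{\rm loc}$, contradicting (4.8). ∎

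**Proof of Theorem 3.2.** Fix $K<\infty$ and apply Lemma 4.2 with $\varepsilon\to0$. Choose $\Psi\ge0$ with $\Psi(v)/v^2\to\infty$ as $|v|\to\infty$ and $\int\Psi\,d\mu<\infty$. We have $\mathbb E\int\Psi\,d\gamma_n=\int\Psi\,d\mu$, and orders are bounded. So the public processes are tight, and Proposition 4.3 gives a $K$-equilibrium.

Next we show that the public processes of these $K$-equilibria are tight as $K\to\infty$. Fix $\eta>0$ and put $\mathcal K_1=\{\mu\}$. Given $\mathcal K_n$, let $C_n$ be the compact closure of the set provided by Lemma 4.4. Choose $R_n$ such that $\int_{|y|>R_n}f_\gamma\,dy\le\eta$ for all $\gamma\in C_n$, and put

$$
\mathcal K_{n+1}=\{\nu_{\gamma,y}:\gamma\in C_n,\ |y|\le R_n\}.
$$

By Proposition 3.1, this set is compact and its elements have the same support as $\mu$. For every $K$, with probability at least $1-N\eta$, we have $\gamma_n\in C_n$ and $|Y_n|\le R_n$ for all $n$. This proves tightness.

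A second application of Proposition 4.3 gives an equilibrium. The measure $\gamma_1$ is deterministic in Lemma 4.2, and hence in both limits, so $\xi_1$ is not used. ∎

### 4.6. Uniqueness in continuous time

We use the following facts from [13, Chapter 7]. For any strategy and any $t<1$, the law of $Y$ on $[0,t]$ is absolutely continuous with respect to Wiener measure $\mathbb W$. Moreover,

$$
Y_t=I_t+\int_0^ta_s\,ds,
$$

where $I$ is an $\mathcal F^Y$-Brownian motion and $a$ is $\mathcal F^Y$-progressive, with $\int_0^ta_s^2ds<\infty$ a.s.

We also use Back's bridge. The insider draws a standard normal $G$ with $V=T(G)$, randomizing if $\mu$ has atoms. She then solves

$$
dB_t=\theta^0_t\,dt+dZ_t,\qquad \theta^0_t=\frac{G-B_t}{1-t},\qquad B_0=0.
$$

The process $B$ is a Brownian motion in its own filtration, and $B_1=G$. Hence

$$
\mathbb E[\theta^0_t\mid\mathcal F_t^B]=0,\qquad\mathbb E(\theta_t^0)^2=\frac1{1-t},\qquad\mathbb E[VB_t]=t\rho .
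$$

**Proof of Theorem 3.3.** Consider any equilibrium.

*Step 1: an upper bound for the profit.* Let $\tau$ be the minimum of $1-1/k$ and the first time at which $\int_0^ta_s^2ds=k$. The integral $\int P\,dY$ is the same in the filtrations $\mathcal F$ and $\mathcal F^Y$. Comparing the two decompositions of $Y$ gives

$$
\int_0^\tau(V-P)\theta\,dt=VI_\tau-\int_0^\tau P\,dI+\int_0^\tau(V-P)a\,dt-\int_0^\tau(V-P)\,dZ .
$$

The two stochastic integrals have mean zero, since $P$ is bounded in $L^2$. The third term has mean zero by rationality. Letting $k\to\infty$ and using (A.1), we obtain

$$
\Pi=\mathbb E[VI_1]\le\rho.\tag{4.9}
$$

*Step 2: deviations that are admissible against every pricing rule.* Put

$$
\tau_k(y)=(1-1/k)\wedge\inf\Big\{t:\int_0^tp(s,y)^2ds\ge k\Big\}.
$$

Then $\tau_k(y)\uparrow1$ for every path $y$. Fix $l\in\mathbb N$, times $s<s'<1$, and a bounded Borel function $\zeta$ of the path up to time $s$. Set

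$$
b(t,y)=\zeta(y)\,1_{\{s<t\le s'\wedge\tau_l(y)\}}.
$$

For $0\le\epsilon\le1$, let $Y^\epsilon=B+\epsilon\int b(t,Y^\epsilon)\,dt$. This equation has an explicit $\mathcal F^B$-adapted solution: add the drift $\epsilon\zeta(B)$ from time $s$ until the stopping time.

For $k\ge l$, let the insider trade at the rate $\theta^0+\epsilon b$ until $\tau_k(Y^\epsilon)$, and stop afterwards. The order flow equals $Y^\epsilon$ while she trades. The strategy is admissible by Cauchy–Schwarz. The stopped price is $\mathcal F^B$-adapted and square integrable, so

$$
\mathbb E\int_0^{\tau_k}p(t,Y^\epsilon)\,\theta^0_t\,dt=0 .
$$

Also $\mathbb E[V\int_0^{\tau_k}\theta^0dt]=\mathbb E[V(B_{\tau_k}-Z_{\tau_k})]\to\rho$ as $k\to\infty$. Since $\mathbb E[V\mid\mathcal F^B_t]=H(t,B_t)$, optimality gives

$$
\Pi\ge\rho+\epsilon\,\mathbb E\int_0^1\big(H(t,B_t)-p(t,Y^\epsilon)\big)\,b(t,Y^\epsilon)\,dt.\tag{4.10}
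$$

Taking $\epsilon=0$ and using (4.9), we find $\Pi=\rho$.

*Step 3: the pricing rule.* By Girsanov's theorem, the law of $Y^\epsilon$ has a density $D_\epsilon$ with respect to $\mathbb W$, and $D_\epsilon\to1$ in every $L^q$, $q<\infty$. For $\epsilon>0$, (4.10) now reads

$$
\mathbb E_{\mathbb W}\Big[D_\epsilon\int_0^1\Big(H\big(t,y_t-\epsilon\textstyle\int_0^tb\big)-p(t,y)\Big)\,b(t,y)\,dt\Big]\le0 .
$$

The functional $\int p\,b\,dt$ is bounded, because of the stopping time $\tau_l$. By monotonicity, the term containing $H$ is dominated by $|H(t,y_t+c)|+|H(t,y_t-c)|$ with $c=\|\zeta\|_\infty$. This function belongs to $L^{3/2}(dt\otimes\mathbb W)$. We may therefore let $\epsilon\to0$. Using both $\zeta$ and $-\zeta$ gives

$$
\mathbb E_{\mathbb W}\int_0^1\big(H(t,y_t)-p(t,y)\big)\,b(t,y)\,dt=0 .
$$

A monotone class argument, followed by $l\to\infty$, proves assertion 2.

*Step 4: the order flow.* Equality holds in (4.9), so $V=T(I_1)$ by (A.2). Rationality then gives $P_t=H(t,I_t)$ for a.e. $t$. Assertion 2 and absolute continuity give $P_t=H(t,Y_t)$ for a.e. $t$. Since $H(t,\cdot)$ is strictly increasing, $Y=I$. This proves assertion 3.

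*Step 5: existence.* We recall Back's verification, to check it under our notion of admissibility. With $\Gamma$ and $\Gamma^*$ as in the appendix, put

$$
F(t,v,y)=\Gamma^*(v)-vy+\mathbb E\,\Gamma\big(y+\sqrt{1-t}\,G\big)\ge0 .
$$

Against Back's pricing rule, Itô's formula shows that $F(t,V,Y_t)+\int_0^t(V-P)\theta\,ds$ is a local martingale. For an admissible strategy it is bounded below by an integrable variable, so it is a supermartingale. Hence $\Pi\le\mathbb EF(0,V,0)=\rho$.

Back's rule is rational for $\theta^0$. This strategy is admissible, because $\mathbb E|(V-P_t)\theta^0_t|\le\|V\|_2(1-t)^{-1/2}$, and its profit is $\rho$. ∎

### 4.7. Convergence of the discrete equilibria

**Proof of Theorem 3.5.** *Step 1: an upper bound for the profit.* Using additional independent randomizers, draw $Z_n'$ from the conditional law of $Z_n$ given $(h_n,Y_n)$. Let $\mathcal G_n$ be generated by $(h_n,Y_n)$ and the first $n$ of these randomizers.

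The triples $(h_n,Y_n,Z'_n)$ and $(h_n,Y_n,Z_n)$ have the same law. Hence $Z'_n$ has density $\varphi$ and is independent of $\mathcal G_{n-1}$. So $W_n=Z'_1+\dots+Z'_n$ is a Gaussian random walk in this filtration. Moreover $\mathbb E[V\mid\mathcal G_n]=P_n$, and therefore

$$
\mathbb E[VZ'_n]=\mathbb E[P_nZ'_n]=\mathbb E[P_nZ_n].
$$

By (4.2) and (A.1),

$$
\Pi=\mathbb E[VW_N]\le\rho.\tag{4.11}
$$

*Step 2: a lower bound for the profit.* We may assume $M_N<\infty$. Let the insider draw a standard normal $G$ with $V=T(G)$, and deviate to

$$
X_n=\beta_n\big(G-\mathbb E[G\mid Y_1,\dots,Y_{n-1}]\big).
$$

Here the conditional expectation is computed under the deviation itself, and $\beta_n>0$ is defined by

$$
\beta_n^2S_{n-1}=\frac{\Delta}{N+1-n},\qquad S_n=\frac{N+1-n}{N+1}.
$$

Since $S_n^{-1}=S_{n-1}^{-1}+\beta_n^2/\Delta$, the Kalman recursion shows that $S_n$ is the conditional variance of $G$ after period $n$. The public history has law $\mathbb Q_N$. Gaussian conditioning gives

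$$
\mathbb E[X_n\mid h_n,Y_n]=\frac{Y_n}{N+2-n},\qquad
\mathbb E[VX_n]=\rho\,\beta_nS_{n-1}\ge\frac\rho{N+1}.
$$

The variables $Y_n$ are centred, with variance at most $2\Delta$. Hence

$$
\sum_n\mathbb E[X_nP_n]\le\sqrt{2\Delta}\,M_N\sum_n\frac1{N+2-n}\le\sqrt{2\Delta}\,M_N\log(N+1).
$$

The deviation is admissible and earns at least $\rho-\varepsilon_N$. Thus $\Pi\ge\rho-\varepsilon_N$.

*Step 3: prices.* By (4.11) and (A.2),

$$
\mathbb E|V-T(W_N)|\le\varepsilon_N/r+\omega(r).
$$

The process $P_n-H(n/N,W_n)=\mathbb E[V-T(W_N)\mid\mathcal G_n]$ is a martingale. Interpolate $W$ by independent Brownian bridges to obtain $B$. Doob's maximal inequality then gives (3.2).

If $D<\infty$, prices lie in $[v_*,v^*]$. So $M_N\le D/2$ and $\rho\le D/2$, which gives the bound on $\varepsilon_N$. Finally, use $\omega(r)\le Dr$ and take $r=\sqrt{\varepsilon_N/D}$. ∎

## 5. Discussion

The pricing rule in Kyle's model is a posterior mean, and the noise traders regularize it whatever the insider does. We have used this to study equilibria without an ansatz.

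- **(Existence)** Bayesian updating is continuous in the joint law of value and order. Together with a bound on orders that follows from optimality, this yields equilibria for any number of periods (Theorem 3.2).
- **(Uniqueness)** In continuous time, the insider earns at most $\rho$ against rational prices, and can secure $\rho$ against any prices. Equality determines the outcome and the pricing rule (Theorem 3.3).
- **(Convergence)** The same two bounds hold approximately in discrete time, and they control the whole price path (Theorem 3.5).

Two restrictions in discrete time remain. Our existence proof needs public signals between periods, because Proposition 3.1 gives no control of the dependence of a strategy on earlier order flows. For unbounded values, including Gaussian ones, convergence is conditional on the growth condition in Remark 3.6. Neither restriction affects Theorem 3.3, which concerns absolutely continuous trading, as in Kyle's formulation.

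## Appendix A. Mathematical complements

Let $\Gamma(w)=\int_0^wT(u)\,du$, and let $\Gamma^*$ be its convex conjugate. The function

$$
\Lambda(v,w)=\Gamma^*(v)+\Gamma(w)-vw
$$

is nonnegative and vanishes when $v=T(w)$. Since $T(G)\in L^2$, the variable $\Gamma(G)$ is integrable, and $\mathbb E\Gamma^*(V)+\mathbb E\Gamma(G)=\rho$. Hence every coupling of $V\sim\mu$ with a standard normal $W$ satisfies

$$
\rho-\mathbb E[VW]=\mathbb E\Lambda(V,W)\ge0.\tag{A.1}
$$

Testing the supremum that defines $\Gamma^*(v)$ at $w+r$ and at $w-r$ gives

$$
\Lambda(v,w)\ge r\big(v-T(w+r)\big),\qquad\Lambda(v,w)\ge r\big(T(w-r)-v\big).
$$

Consequently, for every $r>0$,

$$
\mathbb E|V-T(W)|\le\frac{\rho-\mathbb E[VW]}{r}+\omega(r).\tag{A.2}
$$

Dominated convergence gives $\omega(r)\to0$, so equality $\mathbb E[VW]=\rho$ forces $V=T(W)$. If $D<\infty$, then

$$
\omega(r)=\int\mathbb P(|G-u|\le r)\,dT(u)\le Dr .
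$$
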